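\documentclass[reqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\gep}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\osc}{\mathrm{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The glassy phase of random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a Steinhaus random multiplicative function and let $g$ be a multiplicative function with mean square $\theta$ on the primes. Gorodetsky and Wong found the limit law of $\sum_{m\le x}g(m)f(m)$ for $\theta\le1$. We find it for every $\theta>1$. For $1<\theta<4$ the sum freezes: the limit is isotropic stable of index $2/\sqrt\theta$, with a random scale given by critical multiplicative chaos. A second transition occurs at $\theta=4$, the case of the divisor function. From there on the chaos disappears, the index stays equal to $1$, and the limit is the planar Cauchy law. The same limits hold for short sums of Dirichlet characters.
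\end{abstract}

\noindent{\bf Key words or phrases:} random multiplicative functions, character sums, freezing, glassy phase.

\tableofcontents

\section{Introduction}

Madaule, Rhodes and Vargas \cite{MRV} considered a branching Brownian motion whose particles carry complex weights $e^{-\gamma_0X+i\sqrt2\beta_0Y}$. They worked in the glassy phase, or phase II, of the diagram of Derrida, Evans and Speer \cite{DES}, that is $\gamma_0>\frac12$ and $\beta_0>(1-\gamma_0)_+$. There the total weight at time $t$, multiplied by $t^{3\gamma_0/2}$, converges in law to
\begin{equation}\label{bbm}
c\,N_\alpha^{1/2}\mathcal G,\qquad \alpha=\frac1{2\gamma_0},
\end{equation}
where $\mathcal G$ is a complex Gaussian and $N_\alpha$ is $\alpha$-stable given the derivative martingale. The tree serves as a test case for a behaviour predicted for complex logarithmically correlated fields; see \cite{LRV,HK,Lac}.

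One of the most studied partition functions of this kind comes from number theory. Let $(f(p))_p$ be independent uniform variables on the unit circle, indexed by the primes, and extend $f$ to a completely multiplicative function. This is the usual model of a random Dirichlet character. For a deterministic multiplicative function $g$, Perron's formula gives
\begin{equation}\label{perron0}
S(x):=\sum_{m\le x}g(m)f(m)=\frac{e\sqrt x}{2\pi}\int_\R\frac{F(\gep+ih)\,x^{ih}}{\frac12+\gep+ih}\,dh,\qquad F(w)=\sum_{m\ge1}\frac{g(m)f(m)}{m^{1/2+w}},
\end{equation}
with $\gep=1/\ln x$. If $|g(p)|^2$ has mean $\theta$, the real and imaginary parts of $\ln F$ are logarithmically correlated. Their variances put \eqref{perron0} on the diagonal $\gamma_0=\beta_0=\sqrt\theta/2$ of the phase diagram. The untwisted sum, $g=1$, sits at the triple point.

Harper \cite{Harper} used the link with multiplicative chaos to show that the untwisted sum has first moment of order $\sqrt x\,(\ln\ln x)^{-1/4}$, which proved Helson's conjecture. Gorodetsky and Wong then obtained limit laws, for $\theta<1$ in \cite{GW1,GW2} and at $\theta=1$ in \cite{GW3}; see also \cite{Hardy,HKK}, and \cite{NPS} for a Gaussian analogue. These limits are complex Gaussian with a variance given by a chaos measure. For $\theta>1$, the results known to us are estimates of moments: see Hamdan \cite{Hamdan} for divisor twists and Gerspach \cite{Ger} for the related pseudomoments of powers of $\zeta$. Yet this range contains the most classical twists, such as the number of representations as a sum of two squares ($\theta=2$) and the number of divisors ($\theta=4$).

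\begin{question}\label{question}
Does $S(x)$, suitably normalized, converge in law when $\theta>1$? Is the limit the one suggested by \eqref{bbm}?
\end{question}

We answer this question for all $\theta>1$. There is always a limit. It agrees with the prediction from the tree if and only if $\theta<4$. For $\theta\ge4$, the integral \eqref{perron0} is dominated by rare peaks that escape to infinity along the contour, and the limit is a Cauchy law with a deterministic scale. We also show that these limit laws, and those of Gorodetsky and Wong, hold for Dirichlet characters modulo a prime $Q$ when $\ln x\le(\ln Q)^c$.

Section 2 states the results, explains the two transitions and discusses related models. Section 3 contains the proofs.

\section{Setup and main results}

\subsection{Setup and main results}

We make two assumptions on $g$. For some $\kappa,\theta>0$ and $c_0\in(0,\frac12)$,
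\begin{gather}
\sum_{m\ge1}\frac{g(m)}{m^s}=\exp\Big(\sum_p\sum_{r\ge1}\frac{g_r(p)}{r\,p^{rs}}\Big)\quad(\Re s>1),\qquad\text{with }|g_r(p)|\le\kappa,\label{G1}\\
\sum_{p\le y}|g(p)|^2\ln p=\theta y+O\big(y\,e^{-(\ln y)^{c_0}}\big).\label{G2}
\end{gather}
Thus $g_1(p)=g(p)$, and $|g|\le d_\kappa$, where $d_z$ denotes the coefficients of $\zeta^z$. Examples are $g=d_z$ for $z\in\C\setminus\{0\}$, with $\theta=|z|^2$, and the number of ideals of norm $m$ in a Galois number field of degree $k$, with $\theta=k$.

Write $F=e^L$, where
$$L(w)=\sum_p\sum_{r\ge1}\frac{g_r(p)f(p)^r}{r\,p^{r(1/2+w)}},\qquad\Re w>0.$$
Let $L_t$ be the part of this sum with $\ln p\le e^t$, and let $F_t=e^{L_t}$. Put $\gamma=\sqrt\theta$. For $\theta<4$ we define the critical chaos $M'$ as the limit of a derivative martingale, and we set
\begin{equation}\label{Mprime}
M'(dh)=\lim_{t\to\infty}\Big(t-\frac1\gamma\ln|F_t(ih)|\Big)|F_t(ih)|^{2/\gamma}e^{-t}\,dh,\qquad Z=\int_\R\frac{M'(dh)}{|\frac12+ih|^{2/\gamma}}.
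\end{equation}
We will see that the limit exists vaguely and that $0<Z<\infty$, almost surely. For $\theta\ge4$ we set $Z=1$. Let $N_\alpha$ be a positive variable with $\E[e^{-\lambda N_\alpha}]=\E[e^{-\lambda^\alpha Z}]$ for $\lambda\ge0$. Let $\mathcal G$ be an independent standard complex Gaussian.

\begin{theorem}\label{main}
Assume \eqref{G1} and \eqref{G2} with $\theta>1$, and set
$$\sigma(x)=\sqrt x\times\begin{cases}
(\ln x)^{\sqrt\theta-1}(\ln\ln x)^{-3\sqrt\theta/4}&\text{if }1<\theta<4,\\
\ln x\,(\ln\ln x)^{-1/2}&\text{if }\theta=4,\\
(\ln x)^{\theta/4}&\text{if }\theta>4.
\end{cases}$$
There is a constant $c(g)>0$ such that, in law,
$$\frac1{\sigma(x)}\sum_{m\le x}g(m)f(m)\ \underset{x\to\infty}{\longrightarrow}\ c(g)\,N_\alpha^{1/2}\mathcal G,\qquad\alpha=\max\Big(\frac1{\sqrt\theta},\frac12\Big).$$
\end{theorem}

\begin{rem}
For $\theta\ge4$ the limit has the Cauchy density $\frac c{2\pi}(c^2+|z|^2)^{-3/2}$ on $\C$, for some $c>0$. This applies to $\frac{\sqrt{\ln\ln x}}{\sqrt x\ln x}\sum_{m\le x}d_2(m)f(m)$. The exponents $\sqrt\theta-1$ and $\theta/4$, and the threshold between them, already appear in Gerspach's bounds for pseudomoments \cite{Ger}. We do not obtain a closed formula for $c(g)$.
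\end{rem}

\begin{theorem}\label{characters}
Assume \eqref{G1}. For every $B>0$ there is $c>0$ with the following property. Let $Q$ be prime, let $\chi$ be a uniformly chosen character modulo $Q$, and let $x\to\infty$ with $\ln x\le(\ln Q)^c$. Then $\chi$ and $f$ can be coupled so that, with probability tending to one,
$$\Big|\sum_{m\le x}g(m)\chi(m)-S(x)\Big|\le\frac{\sqrt x}{(\ln x)^B}.$$
In particular, Theorem \ref{main} holds in this range with $\chi$ in place of $f$, and so does the limit law of \cite{GW3} for $g=1$.
\end{theorem}

\subsection{Heuristic of the proof}

From now on we write
$$n=\ln\ln x,\qquad\gep=e^{-n},\qquad s=\tfrac12+ih,\qquad\m_t=t-\tfrac34\ln t,\qquad\beta=\max(\gamma,2).$$
Note that $2\alpha=\beta/\gamma$. Define $\Lambda$ by $\sigma(x)=\sqrt x\,\gep\Lambda$. In the three regimes, $\Lambda$ equals $e^{\gamma\m_n}$, $e^{2n}n^{-1/2}$ and $e^{(1+\theta/4)n}$ respectively.

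The oscillations in \eqref{perron0} leave only the highest peaks of $|F/s|$. These have width $\gep$ and height of order $\Lambda$. On a bounded interval, the peaks of $|F|$ have height about $e^{\gamma\m_n}$ and form a Poisson process with tail index $2/\gamma$ and spatial intensity $M'$. Division by $s$ multiplies the intensity by $|s|^{-2/\gamma}$. This weight is integrable exactly when $\gamma<2$.

When $\gamma>2$, the expected number of peaks of $|F/s|$ above a level $\lambda$ is of order
$$\gep^{-1}\int_\R\P\big(|F(\gep)|>\lambda|h|\big)\,dh=\frac{2\,\E|F(\gep)|}{\gep\lambda}.$$
So the tail index is $1$, whatever the value of $\gamma$. These peaks lie at $|h|=(\ln x)^{\theta/4-1+o(1)}$, and over so long a range the small primes average out. When $\gamma=2$, the peaks lie where $\ln|h|$ is of order $\sqrt n$, and a ballot constraint costs a factor $n^{-1/2}$. In every case the peaks have independent uniform phases. As in \cite{MRV}, scaling and isotropy then identify the limit without a description of the peaks.

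To treat the three regimes together, we condition on the primes with $\ln p\le n^{C}$ and regard their Euler product as a deterministic profile. The other primes are replaced by a Gaussian field, following Saksman and Webb \cite{SW}. The Poisson limit comes from an approximate Mecke equation, in the spirit of the Chen--Stein method, so that only first moments are needed. The barrier estimates follow A\"id\'ekon \cite{Aid}. The use of conditioning and Plancherel's identity to exploit the oscillations is due to Harper \cite{Harper}.

\subsection{Discussion of other models}

The transition at $\theta=4$ is caused by the slow decay of $1/s$, that is, by the sharp cutoff $m\le x$. This mechanism has no counterpart for branching Brownian motion or for the holomorphic chaos of \cite{NPS}, whose contour is a circle.

Two natural problems are not treated here. For real valued random multiplicative functions the Euler product is not stationary in $h$, and our proof uses stationarity. For character sums with $x$ a fixed power of $Q$, only boundedly many moments agree with those of $f$, whereas the proof of Theorem \ref{characters} needs a growing number of them.

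\section{Proofs of Theorems \ref{main} and \ref{characters}}

Constants may depend on $g$, and $n$ is large. We put $H=e^{C_1n}$, where $C_1\ge\theta$ is a large constant. Integrals in $h$ are over $[-H,H]$ unless stated otherwise. Let $\mathcal F_t$ be generated by the $f(p)$ with $\ln p\le e^t$. The law of $F$ is invariant under vertical translations.

We use three standard facts. First, for bounded $\lambda_1,\lambda_2\in\C$, large $t$ and $\Re w_i\ge-10e^{-t}$, expanding each Euler factor gives
\begin{equation}\label{mom}
\E\,e^{\Re(\lambda_1L_t(w_1)+\lambda_2L_t(w_2))}=\prod_{\ln p\le e^t}\exp\Big(\frac{|g(p)|^2}{4p}|\lambda_1p^{-w_1}+\lambda_2p^{-w_2}|^2+O(p^{-3/2})\Big).
\end{equation}
Second, if $Y$ is harmonic and $\psi\ge0$ is convex, the supremum of $\psi(Y)$ on a disc is at most four times its mean on the disc of double radius. We refer to this as subharmonicity. Third, for $T$ large and $3\le t\le C\ln\ln T$,
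\begin{equation}\label{crude}
\P\Big(\sup\big\{|L_{t'}(w)|:\ t'\le t,\ |\Re w|\le e^{-t},\ |\Im w|\le T\big\}>(\ln T)^{2/3}\Big)\le1/T.
\end{equation}
This follows from subharmonicity and the inequalities of Doob and Hoeffding, applied with exponent $\sqrt{\ln T}$.

\subsection{Proof of Theorem \ref{main}}

For an integer $\ell\ge1$, define
$$z(h)=\frac{F_{n-\ell}(\gep+ih)\,x^{ih}}{\Lambda\,(s+\gep)},\qquad\rho(h)=\frac{F}{F_{n-\ell}}(\gep+ih),\qquad\Xi_n=\gep^{-1}\int\delta_{(z(h),\rho(h))}\,dh.$$
Thus $\Xi_n$ is a random measure on $(\C^*)^2$. The following statement is proved in Subsection \ref{tech}.

\begin{proposition}\label{key}
(i) There is $q\in(1,2)$ such that the variables
$$I_t=e^t\int\sup_{|w-ih|\le3e^{-t}}\Big|\frac{F_t(w)}{\Lambda s}\Big|^q\,dh$$
have the following property. For each $\eta>0$ there are constants $C,c>0$ and events $\Omega_n$ with $\liminf\P(\Omega_n)\ge1-\eta$, such that $\P(I_{n-j}>\lambda,\Omega_n)\le C\lambda^{-c}$ for all $\lambda\ge1$ and all integers $0\le j\le2\ln n$.

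(ii) The variable $Z$ is well defined and $0<Z<\infty$ almost surely. For each $\ell$ there are random measures $(\mathcal N_t)_{t>0}$, independent of $Z$, such that $\Xi_n\to\mathcal N_Z$ in law for the vague topology. They satisfy $\E e^{-\mathcal N_t(\varphi)}=e^{-t\Psi(\varphi)}$, where $\Psi\not\equiv0$ and
\begin{equation}\label{scaling}
\Psi\big(\varphi(u\,\cdot,\cdot)\big)=|u|^{2\alpha}\Psi(\varphi),\qquad u\in\C^*.
\end{equation}
\end{proposition}

The supremum of $|F_t(w)/(\Lambda s)|^q$ over $|h|\le H$ and $|w-ih|\le2e^{-t}$ is $O(I_t)$. Hence
\begin{equation}\label{L2}
e^t\int|F_t(w_0+ih)/(\Lambda s)|^2\,dh\lesssim I_t^{2/q}\qquad\text{for }|w_0|\le2e^{-t}.
\end{equation}

\medskip\noindent{\it Step 1: truncated Perron formula.} Suppose that $|c_m|\le d_\kappa(m)$, $-\frac1{10}\le w_0\le\gep$ and $\sum|c_m|^2m^{-1-2w_0}\le\gep^{-C}$. Then
\begin{equation}\label{perron}
\E\Big|\sum_{m\le x}c_mf(m)-\frac1{2\pi}\int\sum_m\frac{c_mf(m)}{m^{s+w_0}}\,\frac{x^{s+w_0}}{s+w_0}\,dh\Big|^2\lesssim x\,\gep^{-C'}H^{-1/4},
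\end{equation}
with $C'$ independent of $C_1$. Indeed, by orthogonality the left side is at most a constant times $\sum|c_m|^2(x/m)^{1+2w_0}\min(1,|H\ln(x/m)|^{-2})$. The terms with $|\ln(x/m)|>H^{-1/2}$ give $O(x\gep^{-C}/H)$. For the others, use the Cauchy--Schwarz inequality and $\sum_{m\le2x}d_\kappa(m)^4\le x\gep^{-C}$. We take $C_1$ so large that these errors are $O(x\gep^2)$. They are then negligible below.

\medskip\noindent{\it Step 2: cancellation from the large primes.} Let $t\ge n/2$. Let $\varrho(h)=(F_{t'}/F_t)(w_0+ih)$, where $(t',w_0)$ is $(\infty,\gep)$ or $(t+1,-e^{-t})$. We claim that for every $\mathcal F_t$-measurable function $k$ on $[-H,H]$,
\begin{equation}\label{sieve}
\E\Big[\Big|\int k(\varrho-1)\,dh\Big|^2\,\Big|\,\mathcal F_t\Big]\lesssim e^{-t}\,\E|\varrho(0)|^2\int|k|^2\,dh.
\end{equation}
The left side is $\sum|g(m)|^2m^{-1-2w_0}|\hat k(\ln m)|^2$, summed over the $m>1$ whose prime factors satisfy $e^t<\ln p\le e^{t'}$. Write $m=p^rm'$ with $p\nmid m'$, and fix $m'$.

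By the Brun--Titchmarsh inequality, the weights $|g(p^r)|^2p^{-r(1+2w_0)}$ with $r\ln p$ in a given interval of length $1/H$ add up to $O(e^{-t}/H)$. (All the terms with $r\ge2$ together give only $O(\exp(-e^t/2))$.) By the Plancherel--P\'olya inequality, the suprema of $|\hat k|^2$ over consecutive intervals of length $1/H$ add up to $O(H\int|k|^2)$. Summing over $m'$ gives the factor $\E|\varrho(0)|^2$ and proves \eqref{sieve}.

\medskip\noindent{\it Step 3: integers without a large prime factor.} Let $S_t$ be the part of $S(x)$ coming from integers whose prime factors all satisfy $\ln p\le e^t$. With $J=\lfloor2\ln n\rfloor$, Rankin's trick gives $\E|S_{n-J}|^2\le x\exp(-e^J)\gep^{-C}=o(x)$.

For $\ell<j\le J$ and $t=n-j$, apply \eqref{perron} to $S_{t+1}-S_t$ with $w_0=-e^{-t}$. By \eqref{sieve} and \eqref{L2}, the resulting integral, divided by $\sigma(x)$, has conditional second moment $O(e^{2j-2e^j}I_t^{2/q})$. By Proposition \ref{key}(i), we have $I_{n-j}\le e^j$ for all these $j$, outside an event of probability $\eta+o(1)+O(e^{-c\ell})$. Therefore $S_{n-\ell}/\sigma(x)\to0$ in probability, as $n\to\infty$ and then $\ell\to\infty$.

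\medskip\noindent{\it Step 4: only the peaks matter.} By \eqref{perron} with $w_0=\gep$,
$$\frac{S(x)-S_{n-\ell}}{\sigma(x)}=\frac e{2\pi\gep}\int z(\rho-1)\,dh+o_\P(1).$$
Let $\Phi(z,\rho)=\frac e{2\pi}z(\rho-1)k_1(|z|)k_2(|\rho|)$, where $k_1,k_2:(0,\infty)\to[0,1]$ are continuous with compact support.

Suppose that $k_1=1$ on $[\delta,1/\delta]$. By \eqref{sieve}, the part of the integral removed by $k_1$ on $\{|z|<\delta\}$ has conditional variance at most $C_\ell\delta^{2-q}I_{n-\ell}$. The set $\{|z|>1/\delta\}$ is empty with high probability. Once $k_1$ is fixed, the part removed by $k_2$ is small by a conditional first moment, because $\ln\rho(h)$ is independent of $\mathcal F_{n-\ell}$ and has bounded exponential moments. Thus
\begin{equation}\label{approx}
\limsup_{n\to\infty}\E\big[\,|S(x)/\sigma(x)-\Xi_n(\Phi)|\wedge1\big]\to0
\end{equation}
as $k_2\uparrow1$, then $k_1\uparrow1$, then $\ell\to\infty$. In particular $S(x)/\sigma(x)$ is tight.

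\medskip\noindent{\it Step 5: the limit.} The laws of $\mathcal N_t(\Phi)$ form a convolution semigroup, and they are isotropic by \eqref{scaling}. So their characteristic functions are $e^{-t\psi_\Phi(\xi)}$, with $\psi_\Phi\ge0$ radial. The characteristic function of $\Xi_n(\Phi)$ therefore tends to $\E e^{-Z\psi_\Phi(\xi)}$.

The map $y\mapsto\E e^{-Zy}$ is a homeomorphism from $[0,\infty]$ to $[0,1]$. Hence \eqref{approx} shows that $\psi_\Phi$ tends to some $\psi$ when the cutoffs are removed, and that the characteristic function of $S(x)/\sigma(x)$ tends to $\E e^{-Z\psi(\xi)}$.

For $u>0$, the function $\Phi_u(z,\rho)=u^{-1}\Phi(uz,\rho)$ has the same form as $\Phi$, with $k_1(u\,\cdot)$ in place of $k_1$. By \eqref{scaling}, $\psi_{\Phi_u}(u\xi)=u^{2\alpha}\psi_\Phi(\xi)$. It follows that $\psi(\xi)=c|\xi|^{2\alpha}$, and $c<\infty$ by tightness. This is the law in Theorem \ref{main}, provided that $c>0$.

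\medskip\noindent{\it Step 6: the limit is not zero.} Suppose that $c=0$. Then $Y_n(r)=x^{-r/2}|S(x^r)|/(\gep\Lambda)$ tends to $0$ in probability for each $r>0$. For $\Re w>0$,
\begin{equation}\label{laplace}
\frac{F(w)}{\frac12+w}=\int_0^\infty e^{-u/2}S(e^u)e^{-wu}\,du.
\end{equation}
Plancherel's identity gives $\int_0^\infty Y_n^2e^{-r}dr\lesssim\gep^{-1}\int_\R|F(\frac\gep2+ih)/(\Lambda s)|^2dh$. The right side is tight. For $|h|\le H$, condition on $\mathcal F_n$ and use \eqref{L2}; the rest has expectation $O(\gep^{-C}/H)$.

It follows that $\int_0^\infty Y_ne^{-r}dr\to0$ in probability. By \eqref{laplace}, this integral bounds $\sup_h|z(h)\rho(h)|$. Hence $\Xi_n\to0$, which contradicts Proposition \ref{key}(ii).\qed

\subsection{Proof of Theorem \ref{characters}}

We approximate band-limited functions by polynomials, as is done in the study of bounded independence \cite{DKN}.

\begin{lemma}\label{match}
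Let $Y,Y'$ be random vectors in $\R^D$ with the same mixed moments up to order $M=2D^{12}$. Suppose that each coordinate of $Y$ is centered and subgaussian with variance proxy at most $D$. Then $Y$ and $Y'$ can be coupled so that $\P(\|Y-Y'\|_\infty>2D^{-2})\to0$ as $D\to\infty$.
\end{lemma}

\proof
Let $\psi(y)=(\sin\pi y)^2/(\pi y)^2$, so that $\sum_{k\in\mathbb Z}\psi(y-k)=1$. Given $Y$, choose $K\in\mathbb Z^D$ equal to $k$ with probability $\psi_k(Y)=\prod_i\psi(D^4Y_i-k_i)$. Choose $K'$ from $Y'$ in the same way. Then $\|Y-D^{-4}K\|_\infty\le D^{-2}$ with probability $1-O(1/D)$, and likewise for $Y'$.

The function $t\mapsto\psi_k(tY)$ is bounded by $1$ on $\R$ and has exponential type at most $2\pi D^{9/2}\|Y\|_2$. By Bernstein's inequality, $\psi_k(Y)$ differs from its Taylor polynomial of degree $M-1$ by at most $(2\pi D^{9/2}\|Y\|_2)^M/M!$. This bound is itself a polynomial of degree $M$, and its expectation is at most $(CD^{11/2}/\sqrt M)^M\le e^{-M}$. Hence $|\P(K=k)-\P(K'=k)|\le2e^{-M}$ for all $k$.

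The $e^{O(D\ln D)}$ points with $\|k\|_\infty\le D^6$ carry all but $o(1)$ of the law of $K$. So the total variation distance between the laws of $K$ and $K'$ tends to $0$.\qed

\medskip
For $\omega\in\{f,\chi\}$, put
$$\mathcal L^\omega(h)=\sum_{p^r\le x}\frac{g_r(p)\omega(p)^r}{r\,p^{rs}},\qquad\mathcal P^\omega=\sum_{0\le j\le2\ln x}\frac{(\mathcal L^\omega)^j}{j!}.$$
Then $\mathcal P^\omega=\sum c_m\omega(m)m^{-s}$, with $|c_m|\le d_\kappa(m)$ and $c_m=g(m)$ for $m\le x$. The coefficients are supported on integers $m\le x^{2\ln x}<Q$ with no prime factor above $x$. By orthogonality of characters, \eqref{perron} with $w_0=0$ holds for $\chi$ as well as for $f$.

By a second moment, $\int|(\mathcal L^\omega)'|^2dh\le H^2$ with high probability. On this event $\mathcal L^\omega$ varies by at most $H^{-1/2}$ between neighbouring points of a grid of mesh $H^{-3}$. Let $Y$ and $Y'$ list the real and imaginary parts of $\mathcal L^f$ and $\mathcal L^\chi$ on this grid, so that $D\asymp H^4$. Their moments agree up to order $M$ when $x^M<Q$, which holds if $c$ is small in terms of $C_1$.

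Lemma \ref{match} now gives a coupling with $\sup|\mathcal L^f-\mathcal L^\chi|\le3H^{-1/2}$, with high probability. If $C_1$ is large, Hoeffding's inequality gives $\sup|\mathcal L^f|\le\frac1{10}\ln H$ with high probability. Then $\sup|\mathcal P^f-\mathcal P^\chi|\lesssim H^{-2/5}$. Taking $C_1$ large in terms of $B$ proves Theorem \ref{characters}.\qed

\subsection{Technical lemmas}\label{tech}

\subsubsection*{Gaussian tools}

Let $W$ be a complex Brownian motion with $\E|W_u|^2=u$. Given $t_0\ge0$, put
$$G_t(w)=\int_{e^{t_0}}^{e^t}e^{-wu}\frac{dW_u}{\sqrt u},\qquad B_t(h)=\Re G_t(ih).$$
For each $h$, the process $B_t(h)$ is a Brownian motion of variance $\frac12$ per unit time. Rescaling $w$ by $e^{t_0}$ reduces $G$ to the case $t_0=0$. All the covariance estimates below follow from
\begin{equation}\label{kernel}
\Big|\int_{u_1}^{u_2}e^{-wu}\frac{du}u\Big|\lesssim\frac1{u_1|w|},\qquad\int_{u_1}^{u_2}|e^{-wu}-1|\frac{du}u\lesssim u_2|w|\qquad(\Re w\ge-C/u_2).
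\end{equation}
The next lemma is a version of the coupling of \cite{SW} with explicit dependence on $w$.

\begin{lemma}\label{coupling}
For each $t_0\ge0$, the family $(f(p))_{\ln p>e^{t_0}}$ can be coupled with $W$ so that
$$\big|(L_{t'}-L_t)(w)-\gamma(G_{t'}-G_t)(w)\big|\le\Theta\,(1+|w|)\exp(-e^{c_0t}/50)$$
for all $t_0\le t\le t'<\infty$ and $\Re w\ge-\min(3e^{-t'},\frac1{10})$. Here $\E\Theta$ is bounded uniformly in $t_0$.
\end{lemma}

\proof
Cut $[e^{t_0},\infty)$ into consecutive intervals $I=(u,u+e^{-u^{c_0}/10}]$. By \eqref{G2}, the isotropic variable $\sum_{\ln p\in I}g(p)f(p)/\sqrt p$ has variance $\theta\int_Idv/v+O(e^{-u^{c_0}})$. The third moments of its terms add up to $O(e^{-u/2})$. By Lindeberg's replacement argument, its Wasserstein distance to $\gamma\int_Iv^{-1/2}dW_v$ is $O(e^{-u/6}+e^{-u^{c_0}/2})$. We use optimal couplings, independently for different $I$.

Inside $I$, the oscillations of both processes are subgaussian with variance proxy $O(e^{-u^{c_0}/10})$. Hence
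$$\mathcal D(u)=\sum_{e^{t_0}<\ln p\le u}\frac{g(p)f(p)}{\sqrt p}-\gamma\int_{e^{t_0}}^u\frac{dW_v}{\sqrt v}$$
converges, and $\E\sup_ue^{u^{c_0}/40}|\mathcal D(u)-\mathcal D(\infty)|\le C$. By Doob's inequality, the partial sums of $\sum g_2(p)f(p)^2/p$ obey the same bound. Integration by parts gives the result for the terms with $r\le2$. The terms with $r\ge3$ are bounded by $C\sum_{\ln p>e^t}p^{-6/5}$.\qed

\medskip\noindent{\it The maximum.} Let $Y$ be a centered Gaussian field, harmonic in a neighbourhood of width $\asymp e^{-t}$ of a vertical segment of bounded length. Suppose that its covariance on each parallel segment is $\frac12\min(t,\ln\frac1{|h-h'|})+O(1)$. Then its maximum on the segment satisfies, for $t\ge1$ and $y\in\R$,
\begin{equation}\label{max}
\P(\max Y\ge\m_t+y)\lesssim(1+y_+)\,e^{-2y-y_+^2/(Ct)}.
\end{equation}
On a lattice of mesh $e^{-t}$ this is \cite[Proposition 1.1]{DRZ}. To pass to the segment, apply subharmonicity to $(Y-\m_t-y+1)_+$ and average over translates of the lattice. Moreover $\max Y-\m_t$ is tight, by \cite[Theorem 1.2]{DRZ}.

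\medskip\noindent{\it Ballot estimates.} Let $(T_i)$ be a random walk from $0$ with $\mathcal N(0,\frac12)$ steps. For $k\ge1$, $k_1,k_2\le k$ and $y_1,y_2\ge0$,
\begin{equation}\label{ballot}
\P\Big(\min_{i\le k_1}T_i\ge-y_1,\ \min_{i\le k_2}(T_{k-i}-T_k)\ge-y_2,\ T_k\in du\Big)\lesssim\frac{(1+y_1)(1+y_2)\,e^{-|u|/(2\sqrt k)}}{\sqrt{(1+k_1)(1+k_2)k}}\,du.
\end{equation}
Indeed, the probability of staying above $-y$ for $j$ steps is $O((1+y)/\sqrt{1+j})$ \cite{Koz}. For $j\le k$ this bound persists with the weight $\cosh(T_j/\sqrt k)$, by optional stopping and Gronwall's lemma. Apply it to the first $\lfloor k_1/3\rfloor$ and the last $\lfloor k_2/3\rfloor$ steps, and use the Gaussian density for the remaining ones.

We also need the local limit theorem for the walk killed below $0$ \cite{Doney,CC}. Let $R$ be its positive harmonic function, normalized by $R(y)\sim y$. Uniformly in $y_1,y_2\in(0,C\sqrt k]$, its $k$-step transition density is $(1+o(1))\frac{R(y_1)R(y_2)}{y_1y_2}$ times that of killed Brownian motion with the same variance.

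\medskip\noindent{\it Tame factors.} Call a variable $Y$, jointly Gaussian with the walk, \emph{tame} if its mean, its variance and $\sup_i|\mathrm{Cov}(Y,T_i)|$ are $O(1)$. By the Cameron--Martin formula, a weight $e^{\pm CY}$ costs a bounded factor and shifts the path by a bounded amount. So a factor $e^{C|Y|}$ may be inserted in any bound derived from \eqref{ballot}. By subharmonicity, $|Y|$ may be replaced by the supremum over a disc of a harmonic family of uniformly tame variables. By convexity, it may be replaced by $\sum c_i|Y_i|$, where the $Y_i$ are uniformly tame and $\sum|c_i|=O(1)$.

\begin{lemma}\label{barrier}
Let $t_0=0$, $a\ge0$ and $1\le N\le\infty$. Then
$$\P\big(\exists t\le N,\ \exists h\in[0,1]:\ a+t-B_t(h)<0\big)\lesssim e^{-2a-ca/\sqrt N}.$$
\end{lemma}

\proof
Put $V_t=a+t-B_t$. Let $O_j(h)$ be the supremum of $B_t(h')-B_j(h)$ over $t\in[j,j+1]$ and $|h'-h|\le e^{-j}$. Suppose that the first crossing occurs in $[j,j+1]$. Then on a set of $h$ of measure at least $e^{-j}$ we have $\min_{i\le j}V_i(h)\ge0$ and $V_j(h)\le O_j(h)$. Tilt by $e^{2B_j(h)-j}$, which makes $V(h)$ driftless, and write $\hat\E$ for the tilted expectation. The probability of such a crossing is at most
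$$e^{-2a}\,\hat\E\big[e^{-V_j+3O_j};\ \min_{i\le j}V_i\ge0\big]\lesssim e^{-2a}(1+a)(1+j)^{-3/2}e^{-ca/\sqrt{1+j}}.$$
Here we used that $O_j$ is at most a tame supremum plus an independent variable with bounded exponential moments. Now sum over $j\le N$.\qed

\subsubsection*{Study of the large primes}

Choose $t_0\in[\frac2{c_0}\ln n,\frac2{c_0}\ln n+1)$ so that $N=n-t_0$ is an integer. Put $\mathcal T=\{t_0,t_0+1,\dots,n\}$ and $d=\frac34\ln n$. A \emph{profile} is a deterministic function $A=A_n:[-H,H]\to\C^*$; it will stand for $F_{t_0}(ih)/(\Lambda s)$. In this part, $\Xi_n$ is built from the Gaussian versions
$$z(h)=A(h)\,x^{ih}e^{\gamma G_{n-\ell}(\gep+ih)},\qquad\rho(h)=e^{\gamma(G_\infty-G_{n-\ell})(\gep+ih)}.$$
Define
$$a(h)=t_0-\m_n-\tfrac1\gamma\ln|A(h)|,\qquad V_t(h)=a(h)+t-t_0-B_t(h),\qquad v=V_n-d,$$
so that $|A|e^{\gamma B_n}=e^{-\gamma v}$. Let $\osc(h)=\sup_{|h'-h|\le e^{-t_0}}|a(h')-a(h)|$.

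Let $\hat\P_h$ be the law tilted by $e^{\beta B_n(h)}$. Under it, $V(h)$ has drift $1-\beta/2\le0$. The analogue of the many-to-one formula is
\begin{equation}\label{tilt}
e^n\,\E[Y]=\varpi(h)\,\hat\E_h[e^{\beta v}Y],\qquad\varpi=\exp\big(t_0+(\tfrac\beta2-1)^2N-\beta a+\beta d\big).
\end{equation}
When $\beta=2$, the same formula holds with $e^t$ and $V_t-d$ in place of $e^n$ and $v$, if $Y$ depends only on the noise up to $e^t$.

Put $\mu=a-(\frac\beta2-1)N$. Let $\iota=a/n$ if $\beta=2$, and $\iota=1$ if $\beta>2$. Set
$$D=\frac\iota{\sqrt n}e^{-\mu^2/n},\qquad\bar D=\frac\iota{\sqrt n}e^{-c|\mu|/\sqrt n},\qquad Z_n=\int\varpi D\,dh.$$
The constant $c>0$ in $\bar D$ may decrease from line to line. A sequence of profiles is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\ln A$ is $n^{O(1)}$-Lipschitz and varies by $o(n)$ on unit intervals;
\item[(A2)] for every $c>0$, $\int\varpi\bar D\,e^{3\,\osc}\,dh=O(1)$;
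\item[(A3)] if $\beta=2$, then $\min a\to\infty$.
\end{itemize}

Suppose first that $\beta=2$. Cut $[-H,H]$ into cells of length between $\frac12e^{-t_0}$ and $e^{-t_0}$, and let $a^*$ be the minimum of $a$ on a cell. By (A2),
\begin{equation}\label{cells}
\sum_{\rm cells}a^*e^{-2a^*-ca^*/\sqrt n}=O(1).
\end{equation}
By Lemma \ref{barrier} and (A3), the event $\Omega$ that $V_t(h)\ge0$ for all $t\le n$ and all $h$ has probability tending to one.

Fix $q<2$ with $2<q\gamma\le\frac94$. Let $n'\in\mathcal T$ with $n'\ge n-2\ln n$, and let $b\ge0$. Define
$$\mathcal A_b(h)=\big\{V_t(h)\ge0\text{ on }\mathcal T\cap[t_0,\tfrac n2],\quad V_t(h)\ge d-b\text{ on }\mathcal T\cap(\tfrac n2,n']\big\}.$$
Let $\mathcal J(h)=e^{n'}e^{q\gamma(d-V_{n'}(h)+Y(h))}$, where $Y(h)$ depends on the noise up to $e^{n'}$ and is tame, or a tame supremum, under $\hat\P_h$.

\begin{lemma}\label{tight}
Let $\beta=2$ and let the profiles be admissible. Uniformly in $n'$ and $b$, we have $\E\int\mathcal J\1_{\mathcal A_b}dh\lesssim e^{b/2}$. Moreover, there is an event $\mathcal B_b$ of probability $O(e^{-b/2})$ such that
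$$\E\Big[\1_{\Omega\setminus\mathcal B_b}\int\mathcal J\1_{\mathcal A_b^c}\,dh\Big]\lesssim e^{-b/4}.$$
In particular, $\P(\int\mathcal J\,dh>\lambda,\Omega)\lesssim\lambda^{-1/2}$ for $\lambda\ge1$.
\end{lemma}

\proof
By \eqref{tilt} and \eqref{ballot}, $\E[\mathcal J\1_{\mathcal A_b}]\lesssim e^{b/2}\varpi\bar D$. This gives the first bound.

On $\Omega\setminus\mathcal A_b(h)$, the minimum of $V(h)-d$ on $\mathcal T\cap(\frac n2,n']$ lies in $[-b'-1,-b')$ for some integer $b'\ge\lfloor b\rfloor$. Let $t$ be the time at which it is attained. Let $\mathcal B_b$ be the event that $t>n'-e^{b'}$ for some such $h$. For fixed $t>n/2$, \eqref{max} on each cell and \eqref{cells} give
$$\P\big(\exists h:\ V_t(h)<d-b'\big)\lesssim(1+b')e^{-2b'}.$$
Summing over $t$ and $b'$, we get $\P(\mathcal B_b)\lesssim e^{-b/2}$.

If $t\le n'-e^{b'}$, then $b'\le\ln n$. Apply \eqref{ballot} before and after time $t$. For given $b'$, the contribution to $\E\mathcal J(h)$ is at most a constant times
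$$\varpi\bar D\,e^{(q\gamma-2)b'}\sum_{n/2<t\le n'-e^{b'}}\Big(\frac n{1+t-n/2}\Big)^{1/2}\frac1{(n'-t)^{3/2}}\lesssim\varpi\bar D\,e^{-b'/4}.$$
Sum over $b'$ and use (A2). For the last assertion, take $b=\ln\lambda$.\qed

\begin{lemma}\label{poisson}
There is a functional $\Psi$, depending only on $\gamma$ and $\ell$ and satisfying \eqref{scaling}, with the following property. For every admissible sequence of profiles, $\Xi_n$ is tight and
$$\E\,e^{-\Xi_n(\varphi)}-e^{-Z_n\Psi(\varphi)}\to0$$
for all Lipschitz $\varphi\ge0$ with compact support in $(\C^*)^2$. If $Z_n\not\to0$ for some admissible sequence, then $\Psi\not\equiv0$.
\end{lemma}

\proof
Put $X=\Xi_n(\varphi)$ and take $n'=n$. When $\beta>2$, let $\mathcal A_b(h)$ be the whole space. Let $X^b$ be the part of $X$ coming from the $h$ for which $\mathcal A_b(h)$ holds.

By (A1), for bounded $y$ we have
\begin{equation}\label{local}
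z(h+\gep y)=e^{-\gamma v+i\vartheta+iy+\gamma\Gamma(y)+o(1)},\qquad\rho(h+\gep y)=e^{\gamma\Gamma'(y)}.
\end{equation}
Here $\vartheta$ is $\gamma\Im G_n(ih)$ plus a deterministic phase, and, with $w=\gep+i(h+\gep y)$,
$$\Gamma(y)=G_{n-\ell}(w)-G_n(ih),\qquad\Gamma'(y)=(G_\infty-G_{n-\ell})(w).$$
The real and imaginary parts of $\Gamma(0)$ and $\Gamma'(0)$ are tame.

For each $\delta>0$, the variable $\Xi_n(|z|\ge\delta)$ is tight. If $\beta=2$ this follows from Lemma \ref{tight}. If $\beta>2$, its mean is $O(\int\varpi\bar D)$ by \eqref{tilt}. Lemma \ref{tight} also gives
\begin{equation}\label{remove}
\lim_{b\to\infty}\limsup_{n\to\infty}\E[(X-X^b)e^{-X}]=0.
\end{equation}

Fix $b$; constants may now depend on it. Consider the measure
$$\Q=\varpi(h)\,dh\otimes e^{-|v|}\1_{\mathcal A_b(h)}\hat\P_h.$$
By \eqref{ballot} and (A2), it has bounded mass, and tame variables have bounded exponential moments under it. It gives small mass to $\{|\mu|>C\sqrt n\}$ when $C$ is large. By \eqref{tilt},
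\begin{equation}\label{palm}
\E[X^be^{-X}]=\Q\big[e^{\beta v+|v|}\varphi(z(h),\rho(h))\,e^{-X}\big].
\end{equation}
The factor in front of $e^{-X}$ is $O(e^{C|\Gamma(0)|})$, hence bounded in $L^2(\Q)$.

Let $k>e^{\ell+1}$ be an integer. Split $X=X_{\rm loc}+X_{\rm mid}+X_{\rm far}$, according to whether the distance to $h$ is below $k\gep$, between $k\gep$ and $e^{-t_0}$, or above $e^{-t_0}$. We call a quantity negligible if it tends to $0$ in $\Q$-measure as $n\to\infty$ and then $k\to\infty$. By (A1) and (A2), we may ignore the $h$ within $k\gep$ of $\pm H$.

\medskip\noindent{\it Step 1: $X_{\rm mid}$ is negligible.} Let $\Delta_t=V_t(h)-V_{t-1}(h)$. Take $j\in\mathcal T$ with $j\le n-\ln k$, and consider the annulus $e^{-j-1}\le|h'-h|\le e^{-j}$. By \eqref{kernel} and Gaussian regression, on this annulus
$$\Re G_{n-\ell}(\gep+ih')-B_j(h)=Y_j(h')+O\Big(1+\sum_te^{-|t-j|}|\Delta_t|\Big).$$
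The field $Y_j$ is centered and independent of $(\Delta_t)$. After rescaling by $e^j$, it satisfies \eqref{max} with $t=n-j$.

Put $\tilde V_j=V_j-d\,\1_{\{j>n/2\}}$. The annulus contributes to $X$ only if the left side of the last display exceeds $\m_{n-j}+\tilde V_j-\osc(h)-C$ somewhere. Given the walk, this has probability at most
\begin{equation}\label{annulus}
C\exp\Big(-\tilde V_j+\osc(h)+C\sum_te^{-|t-j|}|\Delta_t|\Big).
\end{equation}

Let $\beta=2$. Apply \eqref{ballot} before and after time $j$. The integral of \eqref{annulus} against $e^{-|v|}\1_{\mathcal A_b}\hat\P_h$ is at most a constant times
$$\bar D\,e^{\osc}\Big(\frac n{1+|j-n/2|}\Big)^{1/2}\times\begin{cases}(1+j-t_0)^{-3/2}e^{-ca/\sqrt{1+j-t_0}}&\text{if }j\le n/2,\\(n-j)^{-3/2}&\text{if }j>n/2.\end{cases}$$
The sum over $j$ is $\bar De^{\osc}\,O(a^{-1}+n^{-1/2}+(\ln k)^{-1/2})$.

Let $\beta>2$. A probability bounded by \eqref{annulus} is also bounded by any small power of it. Since $V_j-V_n$ has mean $(\frac\beta2-1)(n-j)$, the Cameron--Martin formula then gives the bound $C\bar De^{\osc}e^{-c(n-j)}$. In both cases, (A2) and (A3) show that $\Q(X_{\rm mid}\ne0)\to0$.

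\medskip\noindent{\it Step 2: discretizing the local part.} Replace $dW_u$ by $e^{-ihu}dW_u$, so that the marked point is the origin. Cut $[e^{n-k},e^{n+k}]$ into intervals $I$ of length $3^{-k}$ in the variable $\ln u$. Let $\mathcal E$ be the following family of independent Gaussian variables:
\begin{itemize}
\item the increments $\Delta_t$ for $t\le n-k$;
\item the variable $\Im G_{n-k}(0)$;
\item the real and imaginary parts of the integrals $\int_Iu^{-1/2}dW_u$.
\end{itemize}
The event $\mathcal A_b$ and the variables $v$ and $\vartheta$ are functions of $\mathcal E$.

Define $\Gamma_k$ and $\Gamma_k'$ by freezing the kernels of $\Gamma$ and $\Gamma'$ on each $I$ and discarding them outside $[e^{n-k},e^{n+k}]$. For $|y|\le k+1$, the errors divided by $ke^{-k}$ are tame. Their suprema over $|y|\le k$ therefore have $\Q$-integral $O(k^2e^{-k})$. In \eqref{palm} we may thus replace $\varphi(z(h),\rho(h))e^{-X_{\rm loc}}$ by
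$$\Upsilon_k=\varphi(z_k(0),\rho_k(0))\exp\Big(-\int_{-k}^k\varphi(z_k(y),\rho_k(y))\,dy\Big),$$
where $(z_k,\rho_k)$ is given by \eqref{local} with $\Gamma_k,\Gamma_k'$ and without the $o(1)$.

\medskip\noindent{\it Step 3: decoupling the far part.} Construct $W'$ from $W$ by removing the drift due to the tilt and replacing the components along $\mathcal E$ by independent copies. Then $W'$ is a standard complex Brownian motion independent of $\mathcal E$. This remains true under $\Q$, once normalized, because the weight in $\Q$ depends only on $h$ and $\mathcal E$. Let $G'$, $z'$ and $X'$ be built from $W'$.

Each member of $\mathcal E$ is, up to sign and an additive constant, the real or imaginary part of some $\int_{u_1}^{u_2}u^{-1/2}dW_u$. By \eqref{kernel}, the regression coefficient of $G_t(w)$ on it is $O(1/(u_1|w|\ln(u_2/u_1)))$. The drift contributes $O(e^{-t_0}/|w|)$. So, for $t\in\{n-\ell,\infty\}$ and $\Re w=\gep$,
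\begin{equation}\label{far}
|G_t(w)-G'_t(w)|\le\Theta'\,e^{-t_0}/|w|,
\end{equation}
where $\Theta'$ does not depend on $w$, and $\limsup_n\Q[\Theta']$ is bounded uniformly in $k$.

At distances above $ke^{-t_0}$, the right side of \eqref{far} is at most $\Theta'/k$. Since $\Xi_n(|z|\ge\delta)$ is tight, the contributions of this region to $X$ and to $X'$ have a negligible difference.

Within distance $ke^{-t_0}$ of the marked point, the minimum of $a$ tends to infinity. This is (A3) if $\beta=2$, and it follows from (A1) and $\mu=O(\sqrt n)$ if $\beta>2$. By \eqref{max}, $\sup|z'|\to0$ in that region. By \eqref{far}, also $\sup|z|\to0$ at distances between $e^{-t_0}$ and $ke^{-t_0}$. Hence $X_{\rm far}-X'$ is negligible.

By Steps 1 to 3 and independence, as $n\to\infty$ and then $k\to\infty$,
\begin{equation}\label{factor}
\E[X^be^{-X}]=\E[e^{-X}]\int\varpi\,\hat\E_h[\1_{\mathcal A_b}e^{\beta v}\Upsilon_k]\,dh+o(1).
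\end{equation}

\medskip\noindent{\it Step 4: the local constant.} Fix $k$ and put $U_i=V_{n-i}-d$. The joint law of $\Gamma_k$, $\Gamma_k'$ and $(U_i-v)_{i\le k}$ does not depend on $n$ or $h$. Because of the independent variable $\Im G_{n-k}(0)$, the phase $\vartheta$ modulo $2\pi$ is asymptotically uniform and independent of these variables and of the walk.

Let $\beta=2$. Apply the local limit theorem on each side of time $n/2$. By \eqref{ballot}, only values of order $\sqrt n$ at that time matter, so the jump $d-b$ of the barrier has no effect. On the event that the barrier holds up to time $n-k$, the density of $U_k$ at $y\ge-b$ is therefore
$$(4\pi^{-1/2}+o(1))\,R(y+b)\,D(h),$$
uniformly for bounded $y$ and $\mu=O(\sqrt n)$. If $\beta>2$, the density is $(\pi^{-1/2}+o(1))D(h)$. In both cases it is $O(\bar De^{|y|/2})$. By dominated convergence, the integral in \eqref{factor} is $Z_nK_{b,k}(\varphi)+o(1)$, where
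$$K_{b,k}(\varphi)=c_\beta\int_\R e^{\beta v}\,\hat\E\Big[R(U_k+b)\,\1_{\{\min_{i\le k}U_i\ge-b\}}\Upsilon_k\Big]\,dv.$$
In this formula $\vartheta$ is uniform, and the first two factors in the expectation are absent if $\beta>2$. Translating $v$ and $\vartheta$ gives
\begin{equation}\label{scaleK}
K_{b,k}(\varphi(u\,\cdot,\cdot))=|u|^{\beta/\gamma}K_{b+\gamma^{-1}\ln|u|,\,k}(\varphi).
\end{equation}

\medskip\noindent{\it Step 5: conclusion.} Pass to a subsequence along which $Z_n\to Z_\infty$ and $X$ converges in law. Let $\mathsf L(\lambda)$ be the Laplace transform of the limit. Apply \eqref{remove} and \eqref{factor} to $\lambda\varphi$. This gives
$$-\lambda\mathsf L'(\lambda)=\lim_{b\to\infty}\lim_{k\to\infty}Z_\infty K_{b,k}(\lambda\varphi)\,\mathsf L(\lambda),\qquad\lambda>0,$$
including the existence of the limits. If $Z_\infty=0$, then $\mathsf L=1$. If $Z_\infty>0$, then $K=\lim_b\lim_kK_{b,k}$ exists, and it does not depend on the profiles. We get $\mathsf L(1)=e^{-Z_\infty\Psi(\varphi)}$ with $\Psi(\varphi)=\int_0^1K(\lambda\varphi)\,d\lambda/\lambda$, and \eqref{scaling} follows from \eqref{scaleK}. (If $Z_\infty>0$ never occurs, take $\Psi=0$.)

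Finally, suppose that $Z_\infty>0$. The density estimate of Step 4, with $k=0$, shows that $\Q(0\le v\le1)$ is bounded below. Under $\Q$, the pair $(\Gamma(0),\Gamma'(0))$ is tight, and so is $X$ by Steps 1 and 3. If $\varphi\ge1$ on a large enough compact set, \eqref{palm} is therefore bounded below. Hence $\Psi(\varphi)>0$.\qed

\subsubsection*{Study of the small primes}

\begin{lemma}\label{small}
Let $A(h)=F_{t_0}(ih)/(\Lambda s)$. For each $\eta>0$, these profiles satisfy (A1)--(A3), with deterministic bounds, on events of probability at least $1-\eta-o(1)$. If $\gamma<2$, the limit \eqref{Mprime} exists almost surely, $Z<\infty$, and $Z_n\to Z$ in probability. If $\gamma\ge2$, then $Z_n$ tends in probability to a positive constant.
\end{lemma}

\proof
Condition (A1) follows from \eqref{crude} with $T=2H$ and Cauchy's estimate. For (A2), it suffices to prove that the integral is tight for each $c$.

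\medskip\noindent{\it The case $\gamma<2$.} Here $a=t_0-\frac1\gamma\ln|F_{t_0}(ih)/s|$ and $\varpi D=ae^{t_0-2a-a^2/n}$. Let $G^\circ$ be the Gaussian field started at level $0$, coupled with $f$ by Lemma \ref{coupling}. Put
$$V_t^\circ=t-\Re G_t^\circ(ih),\qquad E_t=L_t(ih)-\gamma G_t^\circ(ih).$$
Almost surely $E_t$ converges locally uniformly in $h$, and $\sup_t|E_t(h)|=O((\ln(3+|h|))^{2/3})$. For the last bound, take $|h|\le T=2^k$. Use \eqref{crude}, which holds equally for $G^\circ$, up to level $\frac2{c_0}\ln\ln T$, and use Lemma \ref{coupling} above that level.

Let $a_j=b+\ln(1+|j|)$ for $j\in\mathbb Z$. By Lemma \ref{barrier}, with probability $1-O(e^{-2b})$ we have $V_t^\circ+a_j\ge0$ on $[j,j+1]$ for all $t$ and $j$. Call this event $\Omega^\circ$. Let $\osc^\circ$ be the oscillation of $V_t^\circ$ at scale $e^{-t}$, which is a tame supremum. Tilting and optional stopping give, for $r\in\{0,1\}$,
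\begin{equation}\label{deriv}
\E\Big[\1_{\Omega^\circ}\int_j^{j+1}(V_t^\circ+a_j)^r\,e^{t-2V_t^\circ+3\,\osc^\circ}dh\Big]\lesssim(1+a_j)\,t^{(r-1)/2}.
\end{equation}
In particular, the nonnegative martingale $\int_j^{j+1}e^{t-2V_t^\circ}dh$ tends to $0$ almost surely. The measures $(V_t^\circ+a_j)e^{t-2V_t^\circ}dh$, with each $h$ killed when $V^\circ(h)$ hits $-a_j$, also form a nonnegative martingale. So they converge weakly, almost surely. On $\Omega^\circ$ the killing has no effect if $b$ is replaced by $b+1$. Together with the convergence of $E_t$, this proves that $M'$ exists.

Passing from $V^\circ_{t_0}$ to $a$ multiplies the integrands in \eqref{deriv} by at most $|j|^{-2/\gamma+o(1)}$ as $|j|\to\infty$. Since $\gamma<2$, we can sum over $j$. This gives (A2), shows that $Z<\infty$, and shows that large $|h|$ contribute little to $Z_n$. The case $r=0$ gives $\int e^{t_0-2a+3\,\osc}dh\to0$, which implies (A3). On compact sets $a=O_\P(t_0)$, so $e^{-a^2/n}\to1$. Hence $Z_n\to Z$.

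\medskip\noindent{\it The case $\gamma\ge2$.} Let $Y_t(h)=|F_t(ih)|/\E|F_t(0)|$. By \eqref{mom} and \eqref{G2}, $\E|F_t(0)|\sim c_ge^{\theta t/4}$ with $c_g>0$. The definitions give
$$\varpi D=(c_g+o(1))\,Y_{t_0}(h)\,\frac{k(\mu/\sqrt n)}{\sqrt n\,|s|},\qquad\gamma\mu=\ln|s|-\big(\tfrac\theta4-1\big)n-\ln|F_{t_0}(ih)|+O(\ln n).$$
Here $k(u)=ue^{-u^2}$ if $\gamma=2$, and $k(u)=e^{-u^2}$ if $\gamma>2$. The same formula holds for $\varpi\bar D$, with $e^{-c|u|}$ in place of $e^{-u^2}$.

Under the law weighted by $Y_{t_0}(h)$, the variables $\osc(h)$ and $t_0^{-1}\ln|F_{t_0}(ih)|$ have bounded exponential moments, by \eqref{mom}. So the integral in (A2) is bounded in $L^1$. For the same reason, we may drop the last two terms of $\gamma\mu$ when computing $Z_n$.

For (A3), let $\gamma=2$. If $a(h)<\frac14\ln n$, then $|F_{t_0}(ih)|>|s|e^{2t_0}\sqrt n$. By subharmonicity and the moment of order $1+\delta$, this happens for some $h$ with probability $O(\delta^{-1}e^{\delta^2t_0}n^{-1/2})$. This tends to $0$ for small fixed $\delta$.

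We are left with $\int Y_{t_0}\,d\nu_n$, where $\nu_n$ is deterministic and its mass has a positive limit. Up to $o(1)$ in total variation, $\nu_n$ has constant density on consecutive intervals of length $T=\exp(n^{1/4})$. By stationarity, it suffices to show that $T^{-1}\int_0^TY_{t_0}dh\to1$ in $L^2$.

For fixed $t$, this holds for $Y_t$ by Kronecker's theorem. By \eqref{mom},
$$\E[Y_{t_0}(0)Y_{t_0}(h)]=\E[Y_t(0)Y_t(h)]\exp\Big(\tfrac12\Re\Sigma(h)+O(e^{-e^t/2})\Big),\qquad\Sigma(h)=\sum_{e^t<\ln p\le e^{t_0}}\frac{|g(p)|^2}{p^{1+ih}},$$
and the first factor on the right is at most $e^{Ct}$. The mean value theorem of Montgomery and Vaughan \cite{MV} states that $\int_0^T|\sum c_mm^{-ih}|^2dh=\sum|c_m|^2(T+O(m))$. It gives
$$\frac1T\int_0^T|\Sigma|^{2j}dh\lesssim j!\,(Ce^{-e^t})^j+\frac{j!\,(Ct_0)^j}T,\qquad j\ge1.$$
Hence the mean of $e^{|\Sigma|}-1$ on $[0,T]$ is $O(e^{-e^t/2}+T^{-1/2}e^{Ct_0})$. Letting $n\to\infty$ and then $t\to\infty$, we see that the variance of $T^{-1}\int_0^TY_{t_0}dh$ tends to $0$.\qed

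\medskip\noindent{\it Proof of Proposition \ref{key}.} Condition on $\mathcal F_{t_0}$, and couple the remaining primes with $W$ by Lemma \ref{coupling}. Since $e^{c_0t_0}\ge n^2$, the coupling error tends to $0$ uniformly for $|w|\le2H$. By \eqref{crude}, $L_{t_0}$ varies by $o(1)$ over distances $e^{-n/2}$. So the arithmetic and Gaussian versions of $z$, $\rho$ and $I_t$ have ratios tending uniformly to one, in probability.

For $\gamma\le2$, part (i) follows from Lemmas \ref{tight} and \ref{small}. Indeed, $|A|e^{\gamma B_t}\le e^{\gamma(d-V_t)}$ for $t\le n$, and the supremum in $I_t$ is tame.

For $\gamma>2$, take $q=\frac32$. Let $M(h)$ be the supremum of $|F_t|$ on the disc $|w-ih|\le4e^{-t}$. By stationarity and \eqref{mom},
$$e^t\int\P\big(M(h)>\lambda\Lambda|s|\big)\,dh\le\frac{2e^t\,\E M(0)}{\lambda\Lambda}\lesssim\frac1\lambda,\qquad\lambda>0.$$
So the integrand of $I_t$ exceeds $\lambda^q$ somewhere with probability $O(1/\lambda)$. The part of $I_t$ where it does not has mean $O(\lambda^{q-1})$. Hence $\P(I_t>\lambda^q)\lesssim1/\lambda$, which proves (i).

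Lemmas \ref{poisson} and \ref{small} give $\E e^{-\Xi_n(\varphi)}\to\E e^{-Z\Psi(\varphi)}$, after multiplying $\Psi$ by a constant if $\gamma\ge2$.

We check that $Z>0$ when $\gamma<2$. By Lemma \ref{coupling} from level $0$ and the tightness of the Gaussian maximum, $\max_{[0,1]}|z|$ is bounded below in probability. By (i) and Cauchy's estimate, $|z|$ and $\gep|z'|$ are bounded above in probability, where $z'$ is the derivative in $h$. So with probability close to one, $|z|$ stays in a compact subset of $(0,\infty)$ on an interval of length $\gtrsim\gep$. Since $\ln\rho(h)$ is tight and independent of $z$, we can make $\limsup\E e^{-\Xi_n(\varphi)}$ arbitrarily small by choosing $\varphi$. Thus $\P(Z=0)=0$.

In all cases, therefore, some admissible sequence has $Z_n\to Z_\infty>0$. By Lemma \ref{poisson}, $\Psi\not\equiv0$, and $e^{-Z_\infty\Psi}$ is the Laplace functional of a random measure. By \eqref{scaling}, so is $e^{-t\Psi}$ for every $t>0$. This proves (ii).\qed

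\begin{thebibliography}{99}\small
\bibitem{Aid} E. A\"id\'ekon, Convergence in law of the minimum of a branching random walk, \emph{Ann. Probab.} 41 (2013).
\bibitem{CC} F. Caravenna, L. Chaumont, An invariance principle for random walk bridges conditioned to stay positive, \emph{Electron. J. Probab.} 18 (2013).
\bibitem{DES} B. Derrida, M. R. Evans, E. R. Speer, Mean field theory of directed polymers with random complex weights, \emph{Comm. Math. Phys.} 156 (1993).
\bibitem{DKN} I. Diakonikolas, D. Kane, J. Nelson, Bounded independence fools degree-2 threshold functions, \emph{FOCS} (2010).
\bibitem{DRZ} J. Ding, R. Roy, O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, \emph{Ann. Probab.} 45 (2017).
\bibitem{Doney} R. A. Doney, Local behaviour of first passage probabilities, \emph{Probab. Theory Related Fields} 152 (2012).
\bibitem{Ger} M. Gerspach, Low pseudomoments of the Riemann zeta function and its powers, \emph{Int. Math. Res. Not.} (2022).
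\bibitem{GW1} O. Gorodetsky, M. D. Wong, Martingale central limit theorem for random multiplicative functions, preprint (2024).
\bibitem{GW2} O. Gorodetsky, M. D. Wong, Multiplicative chaos measure for multiplicative functions: the $L^1$-regime, preprint (2025).
\bibitem{GW3} O. Gorodetsky, M. D. Wong, On the limiting distribution of sums of random multiplicative functions, preprint (2025).
\bibitem{Hamdan} J. Hamdan, Partial sums of random multiplicative functions with supercritical divisor twists, arXiv:2604.05563.
\bibitem{Hardy} S. Hardy, The distribution of partial sums of random multiplicative functions with a large prime factor, preprint (2025).
\bibitem{Harper} A. J. Harper, Moments of random multiplicative functions, I: Low moments, better than squareroot cancellation, and critical multiplicative chaos, \emph{Forum Math. Pi} 8 (2020).
\bibitem{HK} L. Hartung, A. Klimovsky, The glassy phase of the complex branching Brownian motion energy model, \emph{Electron. Commun. Probab.} 20 (2015).
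\bibitem{HKK} H. Hu, Y. H. Kim, X. Kriechbaum, Multiplicative chaos from random multiplicative functions, arXiv:2608.13687.
\bibitem{Koz} M. V. Kozlov, On the asymptotic behavior of the probability of non-extinction for critical branching processes in a random environment, \emph{Theory Probab. Appl.} 21 (1976).
\bibitem{Lac} H. Lacoin, Convergence for complex Gaussian multiplicative chaos on phase boundaries, arXiv:2301.05274.
\bibitem{LRV} H. Lacoin, R. Rhodes, V. Vargas, Complex Gaussian multiplicative chaos, \emph{Comm. Math. Phys.} 337 (2015).
\bibitem{MRV} T. Madaule, R. Rhodes, V. Vargas, The glassy phase of complex branching Brownian motion, \emph{Comm. Math. Phys.} 334 (2015).
\bibitem{MV} H. L. Montgomery, R. C. Vaughan, Hilbert's inequality, \emph{J. London Math. Soc.} 8 (1974).
\bibitem{NPS} J. Najnudel, E. Paquette, N. Simm, Secular coefficients and the holomorphic multiplicative chaos, \emph{Ann. Probab.} 51 (2023).
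\bibitem{SW} E. Saksman, C. Webb, The Riemann zeta function and Gaussian multiplicative chaos: statistics on the critical line, \emph{Ann. Probab.} 48 (2020).
\end{thebibliography}

\end{document}
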